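# Consecutive integers with equally many prime factors or divisors: asymptotics at every scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, for all large $x$, the asymptotic formulae conjectured by Erdős, Pomerance and Sárközy and by Hildebrand for the number of $n\le x$ with $\omega(n)=\omega(n+1)$ or $\tau(n)=\tau(n+1)$. They were previously known only outside an exceptional set of scales. Both follow from a joint local limit theorem valid at every scale.

## 1. Introduction

Write $L=\log\log x$. Erdős, Pomerance and Sárközy [EPS] (for $\omega$) and Hildebrand [Hi] (for $\tau$) conjectured that
$$\#\{n\le x:\omega(n)=\omega(n+1)\}\sim\frac{x}{2\sqrt{\pi L}},\qquad \#\{n\le x:\tau(n)=\tau(n+1)\}\sim\frac{c_\tau x}{2\sqrt{\pi L}}.\tag{1}$$
The constant $c_\tau\approx0.4888$ is identified in [TT].

**Previous results.**

- Heath-Brown [HB] showed that $\tau(n)=\tau(n+1)$ infinitely often. For all large $x$, the number of solutions is $\gg x/L^3$ by [Hi] and $\ll x/\sqrt L$ by [EPS].
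- Goudout [Go1] proved $\#\{n\le x:\omega(n)=k_1,\ \omega(n+1)=k_2\}\ll x/L$. He extended this to more general additive functions in [Go2].
- Tao and Teräväinen [TT] proved (1) for $x$ in a set of logarithmic density one. Andreevski [An] proved a joint local limit theorem on such a set, with error $O(xL^{-17/16})$.
- OpenAI proved the two-point Chowla conjecture, a qualitative two-point Elliott theorem [O1], and the joint Dickman law [O2], all at every scale. See [Li], [TP] and [WY] for subsequent work. A qualitative correlation theorem does not directly give (1), which concerns events of probability about $L^{-1/2}$.

We remove the exceptional set and improve the error term. Fix an integer $h\ge1$ and $\varepsilon>0$.

**Theorem 1.** *Let $f_1,f_2$ be integer-valued additive functions with $f_i(p)=1$ and $0\le f_i(p^\nu)\le\nu$. Let $u_1,u_2$ be multiplicative, with $|u_i|\le1$ and $u_i(p)=1$. Let $C$ be the mean value of $u_1(n)u_2(n+h)$. For all large $x$, uniformly in these functions and in $k_1,k_2\in\mathbb Z$,*
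$$\sum_{\substack{n\le x\\ f_1(n)=k_1,\ f_2(n+h)=k_2}}u_1(n)u_2(n+h)=\frac{Cx}{2\pi L}\exp\Big(-\frac{(k_1-L)^2+(k_2-L)^2}{2L}\Big)+O\big(xL^{-3/2+\varepsilon}\big).$$

**Theorem 2.** *For $f\in\{\omega,\Omega\}$ and all large $x$, uniformly in $m\in\mathbb Z$,*
$$\#\{n\le x:f(n+h)-f(n)=m\}=\frac{x\,e^{-m^2/4L}}{2\sqrt{\pi L}}+O(xL^{-1+\varepsilon}).$$
*For every fixed rational $r>0$,*
$$\#\{n\le x:\tau(n+h)=r\tau(n)\}=\frac{c_{h,r}\,x}{2\sqrt{\pi L}}+O(xL^{-1+\varepsilon}),$$
*where $c_{h,r}>0$ is the density of the $n$ with $\tau(n+h)/(r\tau(n))\in2^{\mathbb Z}$. In particular, (1) holds.*

**Method and credits.** The key idea of [Go2] is that the large primes contribute only a few possible values, while a sieve decouples the friable parts, whose concentration is controlled by Fourier analysis. In §3 this lets us discard integers of atypical factorisation at a cost that is small *relative to* $1/L$, although their density is far larger than $1/L$.

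For the remaining integers we split into low and high frequencies, as in [TT]. The high frequencies require a correlation bound, Proposition 3. Its proof uses the architecture of [O2]: a divisor amplifier, a Cauchy–Schwarz substitution, an independent model, and sampling in cut norm. That argument is qualitative, with the amplifier fixed as $x\to\infty$. We prove a quantitative version that allows phases at the small primes. We then remove the amplifier by a partition of unity.

The methods of [O1], [Li] and [TP] may well give stronger correlation bounds. The new results claimed here are Theorems 1 and 2. No theorem from these papers or from [O2] is assumed.

## 2. Notation and tools

From now on $h$ is any fixed nonzero integer, and implied constants may depend on it. The letter $c$ denotes varying positive constants. We write $e(\alpha)=e^{2\pi i\alpha}$, and $\mathbb E_{n\sim x}$ for the average over $x<n\le2x$. A quantity is *negligible* if it is $O((\log x)^{-c})$. Put
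$$\lambda=\log L,\qquad \eta=\lambda^4/\sqrt L,\qquad P_1=e^{\lambda^7},\qquad Q_1=\exp(L^{3/5}),\qquad w=\log x.$$
Let $S$ be the set of integers with a prime factor in $[P_1,Q_1]$. Note that $Q_1<w$.

**Proposition 3.** *Let $g_1,g_2$ be 1-bounded multiplicative functions with $g_1(p)=\xi$ and $g_2(p)=\zeta$ for all $p$, where $|\xi|=|\zeta|=1$. If $\max(|1-\xi|,|1-\zeta|)\ge\eta$, then*
$$\mathbb E_{n\sim x}(1_Sg_1)(n)(1_Sg_2)(n+h)\ll e^{-c\lambda^2}.$$

We use two standard estimates. First, if $g$ is multiplicative and $0\le g(p^\nu)\le(3/2)^\nu$, then by [HT, Theorem 01],
$$\sum_{n\le y}g(n)\ll y\exp\sum_{p\le y}\frac{g(p)-1}p.\tag2$$
Second, for a character $\chi$ modulo $d$,
$$\sum_{e^A<p\le e^B}\frac{\chi(p)p^{i\theta}}p=1_{\chi=\chi_0}\int_A^Be^{i\theta v}\frac{dv}v+O(1).\tag3$$
By Siegel–Walfisz, (3) holds when $d,|\theta|\le A^{O(1)}$. By the Vinogradov–Korobov zero-free region and Siegel's theorem, it also holds when $(\log x)^{3/4}\le A\le B\le2\log x$, $d\le\log x$ and $|\theta|\le x^2$.

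### The sieve

**Lemma 4.** *Let $r\ge1$, $z\ge2$ and $rL^3\log z\le\log x$. Let $d\le x^{1/10}$, and let $\mathcal Z$ be a set of primes in $(2r,z]$ not dividing $d$. For $p\in\mathcal Z$, let $\Omega_p$ be a set of at most $r$ classes modulo $p$. If $N$ is uniform in an interval of length at least $\sqrt x$, then*
$$\mathbb P\big(N\equiv a\ (d),\ N\notin\Omega_p\ \forall p\in\mathcal Z\big)=\frac{1+O(1/\log x)}d\prod_{p\in\mathcal Z}\Big(1-\frac{|\Omega_p|}p\Big).$$

*Proof.* Apply Bonferroni's inequalities at depth $k=\lceil rL^2\rceil$. The product is at least $e^{-4rL}$, and the truncation changes it by at most $(2rL)^k/k!\le e^{-k}$. The rounding errors total $O((rz)^{k+1}x^{-1/2})=O(x^{-1/3})$. ∎

In the *residue model*, the residues of $N$ to coprime moduli are independent and uniform. Suppose a statistic is constant on each member of a disjoint family of events as in Lemma 4, of total model probability $1-\epsilon$. Then its true law and its model law differ by $O(\epsilon+1/\log x)$ in total variation. In our applications the events specify which primes fall in which special classes. The condition $d\le x^{1/10}$ is checked by Markov's inequality for $\log d$.

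### Short intervals

We use the following case of [MRT, Theorem A.2], with its parameter equal to $1/12$. Suppose $Q_1\le H\le\exp\sqrt{\log x'}$, and that increasing intervals $[P_j,Q_j]$ satisfy, for $j\ge2$,
$$\frac{\log\log Q_j}{\log P_{j-1}-1}\le\frac1{48j^2},\qquad \log P_j\ge12j^2(8\log Q_{j-1}+16\log j).$$
Let $S'$ consist of the integers with a prime factor in every $[P_j,Q_j]$ for which $Q_j\le\exp\sqrt{\log x'}$. Then, for 1-bounded multiplicative $g$,
$$\mathbb E_{N\sim x'}\Big|\frac1H\sum_{N<n\le N+H}1_{S'}(n)g(n)\Big|^2\ll(1+M)e^{-M}+\frac{(\log H)^{1/3}}{P_1^{1/12}}+(\log x')^{-1/50},\tag4$$
where $M=\min_{|\theta|\le x'}\sum_{p\le x'}(1-\Re g(p)p^{i\theta})/p$.

**Lemma 5.** *Let $g$ be 1-bounded and multiplicative, with $g(p)=\zeta$ for $p>\exp((\log x)^{3/4})$, where $|\zeta|=1$ and $|1-\zeta|\ge\eta$. If $x\le x'\le x^2$, $Q_1\le H\le\log x$ and $d\le P_1$, then*
$$\mathbb E_{N\sim x'}\max_r\Big|\sum_{\substack{N<n\le N+H\\ n\equiv r\ (d)}}1_S(n)g(n)\Big|\ll d^2HP_1^{-1/500}.$$

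*Proof.* For $j\ge2$ take $P_j=Q_{j-1}^{200j^2}$ and $\log Q_j=P_{j-1}^{1/(100j^2)}$. These satisfy the conditions above. The ratio $\log P_j/\log Q_j$ is $\ll P_1^{-1/400}\log Q_1$ for $j=2$, and $\ll j^2Q_{j-2}^{-1/2}$ for $j\ge3$. By (2), $S\setminus S'$ has density $O(P_1^{-1/500})$.

Put $d_0=(r,d)$. The indicator of $n\equiv r\ (d)$ is an average, with unimodular coefficients, of the functions $1_{d_0\mid n}\chi(n/d_0)$ with $\chi$ modulo $d/d_0$. Each has the form $\prod_pF_p(v_p(n))$, where $F_p(0)=0$ for $p\mid d_0$. For those $p$ write $F_p=(F_p+1_{\{0\}})-1_{\{0\}}$. This gives a signed sum of at most $d$ multiplicative functions, each 1-bounded and equal to $\chi$ at primes not dividing $d$.

Apply (4) to the product of each of these with $g$. The integral in (3) is within $O(1)$ of a real number in $[0,\log(B/A)]$. Therefore
$$M\ge(1-\max(0,\Re\zeta))L/4-O(1)\gg\lambda^8.$$
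Summing over $r$ finishes the proof. ∎

### Sampling

For a matrix put $\|M\|_\square=\sup_{|u_i|,|v_k|\le1}|\sum u_iv_kM_{ik}|$.

**Lemma 6.** *Let $X_i$ and $Z_{ik}$, for $i,k$ in a finite set $\mathcal W$, be independent finitely-valued random variables. Let $M_{ik}$ be a function of $(X_i,X_k,Z_{ik})$, with $M_{ii}=0$. Suppose every row sum and column sum of $\mathbb E|M_{ik}|^2$ is at most $V$. Then*
$$\mathbb E\|M\|_\square\ll|\mathcal W|\sqrt V+\sum_{i,k}\ \sup_{|f|,|f'|\le1}\big|\mathbb Ef(X_i)f'(X_k)M_{ik}\big|.$$

*Proof.* We may assume that everything is real. By averaging over bipartitions of $\mathcal W$, we may also assume that the row and column indices are disjoint. For independent random vectors $v_i$, symmetrisation and the contraction principle [LT, Theorem 4.12] give
$$\mathbb E\sup_{\|g\|_\infty\le1}\sum_i|\langle v_i,g\rangle|\le\sup_{\|g\|_\infty\le1}\sum_i\mathbb E|\langle v_i,g\rangle|+4\sum_l\Big(\sum_i\mathbb Ev_i(l)^2\Big)^{1/2}.\tag5$$
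Indeed, the deviation is at most $4\mathbb E\|\sum_i\pm v_i\|_1$, with independent random signs.

Let $\overline M=\mathbb E_ZM$. Given the $X_i$, the entries of $M-\overline M$ are independent and centred. Applying (5) to its rows, and then Cauchy–Schwarz, gives $\mathbb E\|M-\overline M\|_\square\ll|\mathcal W|\sqrt V$.

Next condition on the column variables and apply (5) to the rows of $\overline M$. The last term has mean $O(|\mathcal W|\sqrt V)$. The main term equals
$$\sup_{|f_i|\le1}\sum_k\Big|\sum_i\mathbb E_{X_i}f_i(X_i)\overline M_{ik}\Big|.$$
Apply (5) once more, to the vectors $v_k(i,a)=\mathbb P(X_i=a)\overline M_{ik}(a,X_k)$. The last term is again $O(|\mathcal W|\sqrt V)$, and the main term is at most the sum in the statement. ∎

## 3. Deduction of the theorems from Proposition 3

It suffices to treat $x<n\le2x$ and then sum dyadically.

**The friable parts.** Let $z=x^{1/L^4}$, and let $\omega^*(n)$ count the primes in $(Q_1,z]$ dividing $n$. Put $M_0=\prod_{p\le Q_1}p^{\lceil L\rceil}=x^{o(1)}$. By Lemma 4 with $r=2$, the triple
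$$(n\bmod M_0,\ \omega^*(n),\ \omega^*(n+h))$$
follows its model law up to $O(L^{-4})$ in total variation. In the model, the residue is independent of the other two coordinates. Those two have characteristic function
$$\prod_{Q_1<p\le z}\Big(1+\frac{e(\alpha)+e(\beta)-2}p\Big)=\exp\big(L^*(e(\alpha)+e(\beta)-2)+O(1/Q_1)\big),\tag6$$
where $L^*=L+O(\lambda)$. This is $\ll e^{-cL(\alpha^2+\beta^2)}$ on $[-\frac12,\frac12]^2$. Hence each value of the pair has probability $O(1/L)$.

**The other primes contribute few values.** Outside a set of density $O(1/Q_1)$, no $p^2$ with $p>Q_1$ divides $n$. Then $0\le f_i(n)-\omega^*(n)\le\Omega'(n)$, where $\Omega'$ counts prime factors outside $(Q_1,z]$ with multiplicity. By (2), $(3/2)^{\Omega'}$ has mean at most $e^{O(\lambda)}$. Thus
$$|f_i(n)-\omega^*(n)|\le\lambda^2\quad\text{outside a set of density }O(L^{-4}).\tag7$$

**Discarding atypical integers.** Membership of $S$ depends only on $n\bmod M_0$, and fails with probability $O(\lambda^7L^{-3/5})$. Summing over the $O(\lambda^4)$ pairs of values allowed by (7), we get
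$$\mathbb P\big(f_1(n)=k_1,\ f_2(n+h)=k_2,\ \{n,n+h\}\not\subset S\big)\ll\lambda^{11}L^{-8/5}.$$
This is the step that uses Goudout's argument. We may now insert the factor $1_S(n)1_S(n+h)$.

**Fourier inversion.** With $g_1=u_1e(\alpha f_1)$ and $g_2=u_2e(\beta f_2)$, the normalised sum becomes
$$\iint_{[-1/2,1/2]^2}e(-k_1\alpha-k_2\beta)\ \mathbb E_{n\sim x}(1_Sg_1)(n)(1_Sg_2)(n+h)\,d\alpha\,d\beta.$$
By Proposition 3, the region $\max(|\alpha|,|\beta|)>\eta$ contributes $O(L^{-4})$.

Now suppose $|\alpha|,|\beta|\le\eta$. Removing the factors $1_S$ costs $O(\eta)$. By (7), replacing each $f_i$ by $\omega^*$ costs $O(\eta\lambda^2)$. Outside a set of density $O(L^{-4})$, the product $u_1(n)u_2(n+h)$ agrees with a 1-bounded function of $n\bmod M_0$. Such periodic approximations also show that $C$ exists, and that this function has mean $C+O(L^{-4})$. By (6), the average in the integral is
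$$C\,e(L\alpha+L\beta)\,e^{-2\pi^2L(\alpha^2+\beta^2)}+O(L\eta^3).$$
Integration gives the Gaussian main term with error $O(L\eta^5)=O(\lambda^{20}L^{-3/2})$. This proves Theorem 1.

**Proof of Theorem 2.** By (7) and Bernstein's inequality in the model, $|f_i(n)-L|\le L^{1/2+\varepsilon}$ outside a set of density $O(L^{-4})$. Sum Theorem 1 over $k_1$ in this range, with $k_2=k_1+m$. After renaming $\varepsilon$, this gives
$$\sum_{\substack{n\le x\\ f_2(n+h)-f_1(n)=m}}u_1(n)u_2(n+h)=\frac{Cx\,e^{-m^2/4L}}{2\sqrt{\pi L}}+O(xL^{-1+\varepsilon}).\tag8$$
The first assertion follows.

For the second, write $\tau(n)=2^{f(n)}\tau_0(n)$ with $\tau_0(n)$ odd, and $r=2^mr_0$ with $v_2(r_0)=0$. Apply (8) with $f_1=f_2=f$, $u_2=\chi\circ\tau_0$ and $u_1=\overline{u_2}$, where $\chi$ is a character of the discrete group $\mathbb Q_{>0}^\times$. Multiply by $\overline{\chi(r_0)}$ and integrate over $\chi$. This detects the condition $\tau_0(n+h)=r_0\tau_0(n)$. By dominated convergence the constant becomes $c_{h,r}$.

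To see that $c_{h,r}>0$, first fix the valuations of $n$ and $n+h$ at the primes dividing $2h$ by a congruence. Then prescribe exact powers of two further primes, one dividing $n$ and one dividing $n+h$, to obtain the ratio $r_0$. Finally, forbid all other prime squares. These conditions define a set of positive density. ∎

## 4. Random divisors

Fix $T$ with $L^{2/3}\le\log T\le2L^{2/3}$. A negligible quantity remains negligible when multiplied by $T^{O(1)}$. Put
$$J=\lfloor T^{1/3}\rfloor,\qquad\delta=T^{-0.339}.$$
The choice of $\delta$ uses $1/3<0.339<(\log2)/2$.

Let $\mathcal P_0$, $\mathcal P$ and $\mathcal Q$ be the sets of primes in $(w,e^{T/L^2}]$, $(w,e^T]$ and $(e^T,e^{2T}]$ respectively. A subscript on $\omega$ restricts the primes counted. Let $\mathcal B$ be the set of products $qd$, where $q\in\mathcal Q$ and $d\le e^{T^2}$ is a squarefree product of primes of $\mathcal P$. Thus $\sum_{b\in\mathcal B}1/b\ll T$.

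Set $\rho(n)=2^{-\omega_{\mathcal P}(n)}$ if this is at most $\delta$, and $\rho(n)=0$ otherwise. Define
$$\rho_1=\rho1_{\mathcal B},\qquad\rho_0=\rho1_{\omega_{\mathcal Q}=0},\qquad\psi(n)=\min(\delta,2^{-\omega_{\mathcal P_0}(n)}),\qquad\nu_n(b)=1_{b\mid n}\rho_1(b)\rho_0(n/b).$$
Then $\rho\le\psi$ and $\sum_b\nu_n(b)\le1$.

Let $X,X'$ be independent random squarefree integers, each containing every $p\in\mathcal P\cup\mathcal Q$ independently with probability $1/p$. By Mertens' theorem,
$$\bar\psi:=\mathbb E\psi(X)\ll(L^3/T)^{1/2}.$$

Fix a smooth even function $\kappa$ with $1_{[-1,1]}\le\kappa\le1_{[-2,2]}$. For $|\gamma|=1$ define
$$D_{j,I}(n,n')=\sum_{\substack{b\equiv b'\ (j)\\ \log(b'/b)\in I}}\nu_n(b)\nu_{n'}(b')\gamma^{\Omega(b)-\Omega(b')},$$
$$A_\theta(n)=1_{\omega_{\mathcal Q}(n)=1}\prod_{\substack{q\mid n\\q\in\mathcal Q}}q^{i\theta}\prod_{\substack{p\mid n\\p\in\mathcal P}}\frac{1+\gamma p^{i\theta}}2,\qquad \Delta_K(n,n')=\frac1{2\pi}\int\kappa\Big(\frac{\theta T}K\Big)A_\theta(n)\overline{A_\theta(n')}\,d\theta.$$
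Write $D^+$ for $D$ with $\gamma=1$. Since $1_{\omega_{\mathcal Q}=1}=\int_0^1e(\beta(\omega_{\mathcal Q}-1))\,d\beta$, we have:

$(\ast)$ *$A_\theta$ is an average, with unimodular coefficients, of 1-bounded multiplicative functions that equal $1$ at powers of primes outside $\mathcal P\cup\mathcal Q$.*

The Fourier treatment of random divisors in the next lemma goes back to Maier and Tenenbaum [MT].

**Lemma 7.** *Let $1\le j\le J$ and $2\le K\le T^{1/4}$. Let $I\subset[-\log T,\log T]$ be an interval with $|I|\le4$. With all kernels evaluated at $(X,X')$:*

(a) $\mathbb ED^+_{j,I}\ll(|I|+T^{-5})/(\varphi(j)T)$;

(b) $\mathbb E(D_{j,I}^+)^2\ll T^{0.001}/(\varphi(j)T)^2$ *and* $\mathbb E|\Delta_K|^2\ll(\log K)/T^2$;

(c) $\mathbb E\big|\varphi(j)D_{j,I}-|I|\Delta_K\big|\ll K^{-c}/T$.

*Proof.* Give $(\mathbb Z/j)^\times\times\mathbb R$ the product of the uniform probability and Lebesgue measure. For a function $W$ on this group, put
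$$\Phi_W(r,v)=2^{-\omega_{\mathcal P}(X)-\omega_{\mathcal P}(X')}\sum_{d,d'}\gamma^{\Omega(d)-\Omega(d')}W\big(rd'/d,\ v+\log(d'/d)\big),$$
where $d,d'$ run over the divisors of the $\mathcal P$-parts $X_{\mathcal P},X'_{\mathcal P}$. If $X$ and $X'$ each have exactly one prime factor in $\mathcal Q$, say $q$ and $q'$, put $\Lambda_W=\Phi_W(q'/q,\log(q'/q))$. Otherwise put $\Lambda_W=0$. We use
$$W_1=\varphi(j)1_{r=1}1_I(v),\qquad W_2=\frac1{2\pi}\int\kappa(\theta T/K)e^{-i\theta v}d\theta,\qquad W_3=W_1-|I|W_2.$$
All three have $L^1$ norm $O(1)$, and $\Lambda_{W_2}=\Delta_K$.

Divide the range of $\log q'$ into intervals of length $T^{-10}$. By Brun–Titchmarsh, each interval and class modulo $j$ carries $\sum1/q'\ll T^{-11}/\varphi(j)$. The supremum of $\Phi_W$ and its variation in $v$ are $O(J)$. Hence
$$\mathbb E\big(|\Lambda_W|^k\mid X_{\mathcal P},X'_{\mathcal P}\big)\ll T^{-1}\big(\|\Phi_W\|_k^k+T^{-5}\big)\qquad(k=1,2).\tag9$$
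This remains true when the pairs $(d,d')$ are restricted to a subset.

We obtain $\varphi(j)D_{j,I}$ from $\Lambda_{W_1}$ by deleting certain pairs: those with $\max(d,d')>e^{T^2}$, and those for which $\rho$ vanishes at $d$, $d'$, $X_{\mathcal P}/d$ or $X'_{\mathcal P}/d'$. So (9) with $k=1$ proves (a).

A uniformly chosen divisor of $X_{\mathcal P}$ contains each $p\in\mathcal P$ independently with probability $1/(2p)$, as does its cofactor. Its number of prime factors has mean $(\frac12+o(1))\log T$, while $0.339/\log2<0.49$. By Chernoff's and Markov's inequalities, the expected proportion of deleted pairs is $O(T^{-c})$. Thus (9) gives
$$\mathbb E|\varphi(j)D_{j,I}-\Lambda_{W_1}|\ll T^{-1-c}.\tag{10}$$

By Plancherel, $\|\Phi_W\|_2^2=\frac1{2\pi}\sum_{\chi\bmod j}\int|\widehat W(\chi,\theta)|^2U(\chi,\theta)\,d\theta$, where
$$U=\prod_{p\mid X_{\mathcal P}}\Big|\frac{1+z_p}2\Big|^2\prod_{p\mid X'_{\mathcal P}}\Big|\frac{1+z_p}2\Big|^2,\qquad z_p=\gamma\chi(p)p^{i\theta}.$$
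Here $\widehat W_1\ll\min(1,1/|\theta|)$ and $\widehat W_2=1_{\chi=\chi_0}\kappa(\theta T/K)$. Frequencies $|\theta|>T^5$ contribute $O(T^{-4})$, so assume $|\theta|\le T^5$.

Put $y=T^{0.999}$ if $\chi\ne\chi_0$, and $y=\min(T^{0.999},1+T|\theta|)$ if $\chi=\chi_0$. By (3), $\sum_{e^{T/y}<p\le e^T}z_p/p=O(1)$. Let $n_y$ be the number of prime factors of $X$ in $(e^{T/y},e^T]$ plus the corresponding number for $X'$. Taking products over this range,
$$\mathbb EU\le\prod\Big(1+\frac{\Re z_p-1}{2p}\Big)^2\ll\frac1y,\qquad\mathbb E2^{n_y}U\le\prod\Big(1+\frac{\Re z_p}p\Big)^2\ll1.\tag{11}$$

*Proof of (b).* The first bound in (11) gives $\mathbb E\|\Phi_{W_2}\|_2^2\ll(\log K)/T$. It also shows that $\chi_0$ contributes $O(T^{-0.999})$ to $\mathbb E\|\Phi_{W_1}\|_2^2$.

The kernel $D^+$ vanishes outside the event $\mathcal E$ that $2^{-\omega_{\mathcal P}(X)-\omega_{\mathcal P}(X')}\le\delta^4$. For $\chi\ne\chi_0$, estimating the primes below $\exp(T^{0.001})$ trivially,
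$$\mathbb E1_{\mathcal E}U\le\delta^4\prod_{p\in\mathcal P}(1+\Re z_p/p)^2\ll\delta^4T^{0.002}.$$
Since $J\delta^4T^{0.002}\le T^{-1}$, (b) follows from (9).

*Proof of (c).* Let $\mathcal G$ be the event that $n_y\ge1.98\log y$ for all $y\in[K,T^{0.999}]$. Since $\mathbb En_y=2\log y+o(1)$, Chernoff's inequality at dyadic values of $y$ gives $\mathbb P(\mathcal G^c)\ll K^{-c}$. By (9) with $k=1$,
$$\mathbb E1_{\mathcal G^c}|\Lambda_{W_3}|\ll K^{-c}/T.$$

For $y\ge K$, (11) gives $\mathbb E1_{\mathcal G}U\ll y^{-1.37}$. For $|\theta|\le K/T$ we have $\widehat W_3(\chi_0,\theta)\ll|\theta|\log T$. Consequently
$$\mathbb E1_{\mathcal G}\|\Phi_{W_3}\|_2^2\ll JT^{-1.36}+K^{-0.37}T^{-1}+(K/T)^3\log^2T\ll K^{-c}/T.$$
Now (9) with $k=2$, Cauchy–Schwarz and (10) give (c). ∎

**Lemma 8.** *Let $1\le j\le J$, let $I\subset(0,1]$ be an interval, and let $|f|,|f'|\le1$. Then, uniformly, the following is negligible:*
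$$\mathbb Ef(X)f'(X')\sum_{\substack{b\equiv b'\ (j)\\\log(b'/b)\in I}}\nu_X(b)\nu_{X'}(b')\gamma^{\Omega(b)-\Omega(b')}\Big(\psi\Big(\frac{b'-b}j\Big)-\bar\psi\Big).$$

*Proof.* We first show that, for $A\ge e^T$, any interval $\mathcal A\subset[1,A]$ and any real $\theta$,
$$\sum_{a\in\mathcal A}(\psi(a)-\bar\psi)e(a\theta)\ll AT^2/w.\tag{12}$$
By Möbius inversion, $\psi(a)-\bar\psi=\sum_d\beta_d(1_{d\mid a}-1/d)$. Here $d$ runs over squarefree products of primes of $\mathcal P_0$, and $|\beta_d|\le2^{\omega(d)}$. By Rankin's trick with exponent $L^2/T$, the terms $d>e^{T/4}$ contribute $O(Ae^{-L^2/4}T^6)$.

For $d\le e^{T/4}$ let $S_d=\sum_{a\in\mathcal A}(1_{d\mid a}-1/d)e(a\theta)$. Choose a reduced fraction $u/v$ with $v\le e^{T/2}$ and $|\theta-u/v|\le e^{-T/2}/v$. There are three cases.

- If $v=1$, partial summation gives $S_d\ll1+Ae^{-T/2}$.
- If $v\nmid d$, both $\theta$ and $d\theta$ are at distance at least $1/(2v)$ from $\mathbb Z$. So $S_d\ll e^{T/2}$.
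- If $v>1$ and $v\mid d$, then $v>w$. We use $S_d\ll A/d$ and $\sum_{v\mid d}|\beta_d|/d\ll T^2/w$.

Since $\sum_{d\le e^{T/4}}|\beta_d|\ll Te^{T/4}$, (12) follows.

The expression in the lemma has the form
$$\sum_b\sum_{a\in b\mathcal J}\alpha(b)\alpha'(b+ja)(\psi(a)-\bar\psi),$$
where $\mathcal J\subset(0,2]$ is an interval and $|\alpha(b)|,|\alpha'(b)|\le1_{\mathcal B}(b)/b$. Put $\epsilon=w^{-1/2}$ and divide the range of $b$ into $O(T^2/\epsilon)$ intervals $(B,(1+\epsilon)B]$. On each, replacing $b\mathcal J$ by $B\mathcal J$ costs $O(\epsilon^2)$. By (12), Parseval's identity and $\sum_{b>B}b^{-2}\ll1/B$, the resulting sum is $O(T^2/w)$. The total is $O(T^4w^{-1/2})$. ∎

## 5. The amplified correlation

Define the amplifier
$$R_T(n)=T\sum_{J\le b/a\le2J}\nu_n(b)\nu_{n+h}(a).$$

**Proposition 9.** *Let $|F|\le1$, and let $G=1_Sg$ with $g,\zeta$ as in Lemma 5. Suppose $F(pn)=\xi F(n)$ and $G(pn)=\zeta G(n)$ for all $n$ and all $p\in\mathcal P\cup\mathcal Q$, where $|\xi|=1$. Then*
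$$B:=\mathbb E_{n\sim x}F(n)G(n+h)R_T(n)\ll P_1^{-c}.$$

In the proof we take $\gamma=\xi\zeta$ and $K=P_1^{1/4000}$.

### Step 1. Cauchy–Schwarz

Writing $n=bs$ and $n+h=at$,
$$B=\frac Tx\sum_{a,s}\rho_1(a)\rho_0(s)\zeta^{\Omega(a)}F(s)\sum_b\rho_1(b)\rho_0(t)\xi^{\Omega(b)}G(t).$$
The inner sum is subject to
$$t=(bs+h)/a\in\mathbb Z,\qquad J\le b/a\le2J,\qquad x<bs\le2x.\tag{13}$$
For $a\in\mathcal B$ we have $(a,h)=1$, so the admissible $b$ lie in a single class modulo $a$. By (2),
$$\sum_a\rho_1(a)\sum_{s\le2x/(aJ)}\rho_0(s)\ll\frac xJ\prod_{p\in\mathcal P}\Big(1+\frac1{2p}\Big)\Big(1-\frac1{2p}\Big)\ll\frac xJ.$$
Apply Cauchy–Schwarz and enlarge the outer sum by positivity. Keeping the conditions (13),
$$|B|^2\ll\frac{T^2}{xJ}\sum_{a,s\ge1}\psi(a)\psi(s)\sum_{r\bmod a}\Big|\sum_{b\equiv r\ (a)}\rho_1(b)\rho_0(t)\xi^{\Omega(b)}G(t)\Big|^2.\tag{14}$$

Consider the diagonal terms. For fixed $a,b$, which are necessarily coprime, we have $(s,t)=(s_0+ak,t_0+bk)$ with $k$ in an interval of length $x/(ab)$. For each $p\in\mathcal P_0$ not dividing $ab$, sieve each of the two classes $p\mid s$ and $p\mid t$ independently with probability $1/2$. Averaging Lemma 4 over these choices gives
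$$\sum_k\psi(s)\psi(t)\ll\frac x{ab}\cdot\frac{L^3}T.$$
The omitted primes are harmless, since their reciprocal sum is $O(T^2/w)$.

By (2), $\sum_{a\asymp b/J}\psi(a)/a\ll(L^3/T)^{1/2}$. Also $\sum_b\rho_1(b)/b\ll T^{1/2}$ and $(\rho_1(b)\rho_0(t))^2\le\delta^2\rho_1(b)\psi(t)$. So the diagonal contributes
$$\ll L^{9/2}T\delta^2/J\ll T^{-0.01}$$
to (14).

### Step 2. The off-diagonal terms are correlations at short shifts

Up to conjugation, the remaining pairs are $(b,t)$ and $(b',t')=(b+ja,\ t+js)$ with $1\le j\le J$. Put $N=bt'$. Then $b't=N+hj$, and
$$\xi^{\Omega(b)-\Omega(b')}G(t)\overline{G(t')}=\gamma^{\Omega(b)-\Omega(b')}\,\overline{G(N)}\,G(N+hj).$$

Conversely, suppose $b<b'$ lie in $\mathcal B$, with $b\equiv b'\ (j)$, $b\mid N$ and $b'\mid N+hj$. Put $t'=N/b$ and $t=(N+hj)/b'$. Since $j<w$, we have $(b,j)=1$, so $t\equiv t'\ (j)$. We recover the integers
$$a=\frac{b'-b}j,\qquad s=\frac{t'-t}j=\frac{aN-hb}{bb'},\tag{15}$$
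which satisfy $at-bs=h$.

With $y=b/a$, we have $b'/a=y+j$, $b's=N/y-h$ and $bs=N/(y+j)+O(1)$. Cover $[xJ/2,5xJ]$ by consecutive blocks of $\lceil\sqrt x\rceil$ integers. For $N$ in the block starting at $N_*$, replace the size conditions (13) on both $b$ and $b'$ by
$$y,\ y+j\in\mathcal Y:=[J,2J]\cap[N_*/(2x),N_*/x).$$
This affects only terms with $bs$ or $b's$ within $O(\sqrt x)$ of $x$ or $2x$. By the divisor bound there are at most $x^{1/2+o(1)}$ of them.

Since $b'/b=1+j/y$, the new condition says that $\log(b'/b)$ lies in an interval $I_j\subset(0,1]$ depending on the block. Moreover,
$$m_j:=\frac{|I_j|}j=\int_{y,\,y+j\in\mathcal Y}\frac{dy}{y(y+j)}\quad\text{is nonincreasing in }j\text{ and at most }1/J.\tag{16}$$

With $a,s$ as in (15), define
$$M(N,j)=T^2\sum_{\substack{b\equiv b'\ (j)\\\log(b'/b)\in I_j}}\nu_N(b)\nu_{N+hj}(b')\gamma^{\Omega(b)-\Omega(b')}\psi(a)\psi(s).$$
Then $|M|\le T^2$. Averaging $N$ over all the blocks, we have shown
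$$|B|^2\ll T^{-0.01}+\Big|\mathbb E_N\sum_{j\le J}\overline{G(N)}G(N+hj)M(N,j)\Big|.\tag{17}$$

We shall replace $M$ by
$$M^\sharp(N,j)=T^2\bar\psi^2\frac{|I_j|}{\varphi(j)}\Delta_K(N,N+hj).$$
Fix a block and let $N$ be uniform in it. Put $\mathcal W=\{i\in\mathbb Z:|i|\le(|h|+1)J\}$. Let $\mathbf M(N)$ be the matrix on $\mathcal W^2$ whose $(i,i+hj)$ entry is $(M-M^\sharp)(N+i,j)$ for $1\le i,j\le J$, with all other entries zero. Averaging over the shifts $N\mapsto N+i$ shows that the replacement costs at most
$$J^{-1}\mathbb E\|\mathbf M(N)\|_\square+O(x^{-1/3}).\tag{18}$$

### Step 3. An independent model

Define a model matrix by two substitutions. In $\nu$ and $\Delta_K$, replace the integers $N+i$ by independent copies $X_i$ of $X$. Replace each $\psi(s)$ by a further independent copy $Z_\sigma$ of $\psi(X)$, one for each summation index $\sigma=(i,j,b,b')$.

**Claim.** *The laws of $\mathbf M(N)$ and of the model matrix are at negligible total variation distance.*

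Call $\sigma$ *present* if $b\mid N+i$ and $b'\mid N+i+hj$. This has probability $O(1/(bb'))$. It forces $(b,b')=1$, and hence $(a,b)=1$. Put $r_\sigma=hb/a-i$, so that
$$bb's=a(N-r_\sigma).$$
The reduced denominator of $r_\sigma$ is $a/(a,h)$, which exceeds $1$ because $a\ge e^T/(2J)$. The following four events have negligible probability.

1. *Some $N+i$ with $i\in\mathcal W$ is divisible by $p^2$, with $p\in\mathcal P\cup\mathcal Q$.* The probability is $O(J/w)$.

2. *For some present $\sigma$, a prime $p\in\mathcal P_0$ divides both $s$ and some $N+i'$ with $i'\in\mathcal W$.* Then $p$ divides the nonzero integer $a(r_\sigma+i')$, which leaves $O(T^2)$ choices of $p$. Also $p\nmid a$, since $at-bs=h$. So $N$ lies in one class modulo $pbb'$. Summing gives probability at most $T^{O(1)}/w$.

3. *More than $w^{1/10}$ indices are present, or more than $w^{1/10}$ primes of $\mathcal P\cup\mathcal Q$ divide $\prod_{i\in\mathcal W}(N+i)$.* Both counts have mean at most $T^{O(1)}$, so Markov's inequality applies.

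4. *Two distinct present indices have $r_\sigma=r_{\sigma_2}$.* If $(i_2,j_2)=(i,j)$, then $b/a=b_2/a_2$, forcing $\sigma=\sigma_2$. So $\sigma_2$ involves a third position of $\mathcal W$. Given $\sigma,i_2,j_2$, the denominator leaves $O(1)$ choices of $a_2$, each of which determines $b_2$ and $b_2'$. The third position must therefore have a specified divisor exceeding $e^T$, necessarily coprime to $bb'$. The total probability is at most $T^{O(1)}e^{-T}$.

The bounds for events 3 and 4 also hold in the residue model.

Outside events 1 and 2, the matrix is determined by two sets of data. The first records which primes of $\mathcal P\cup\mathcal Q$ divide each $N+i$, and so determines the present indices. The second records, for the remaining primes of $\mathcal P_0$, which congruences $a(N-r_\sigma)\equiv0\ (p)$ hold for present $\sigma$.

Outside event 3, these data are constant on events of the type in Lemma 4, with $r=2w^{1/10}$ and $z=e^{2T}$. The logarithm of the prescribed modulus has model mean $O(rT)$. We may therefore pass to the residue model at negligible cost.

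In that model, the first set of data is within $O(J^2/w)$ of independent copies $X_i$. Condition on it. For the remaining primes, the residues $N\bmod p$ are independent and uniform outside $|\mathcal W|$ classes.

Call a prime *bad* if it divides some $X_i$, some $a$ belonging to a present index, or the numerator of one of the nonzero numbers $r_\sigma-r_{\sigma_2}$ or $r_\sigma+i'$. There are at most $r^2T^{O(1)}$ bad primes. For every other prime, the classes $r_\sigma\bmod p$ are distinct and allowed. Their indicators are then within $O(r^2/p^2)$ of independent Bernoulli variables of mean $1/p$. Each bad prime costs $O(r/w)$. The total error is at most $r^3T^{O(1)}/w$, which proves the claim.

### Step 4. The cut norm in the model

Write $M_j$ and $M_j^\sharp$ for the two parts of a model entry with shift $hj$. Put $J_0=JT^{-0.005}$. Negligible errors are omitted in this step.

*Small shifts.* By Lemma 8, $\mathbb E|M_j|\le T^2\bar\psi^2\,\mathbb ED^+_{j,I_j}$. Lemma 7(a), Lemma 7(b) and (16) give
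$$\sum_{j\le J_0}\mathbb E(|M_j|+|M_j^\sharp|)\ll L^4J_0/J.$$
We discard these entries.

*Test functions.* Average over the $Z_\sigma$, then apply Lemma 8 and Lemma 7(c). For $|f|,|f'|\le1$,
$$\big|\mathbb Ef(X)f'(X')(M_j-M_j^\sharp)\big|\ll L^3K^{-c}/\varphi(j).$$
The sum of these bounds over $j\le J$ is $O(L^4K^{-c})$.

*Second moments.* Regarding $\nu_X$ as a measure, put
$$D^*=\sum_{r\bmod j}\ \sum_{0\le k\le2T^2}\nu_X\{b\equiv r:\lfloor\log b\rfloor=k\}\ \nu_{X'}\{b'\equiv r:\lfloor\log b'\rfloor\in\{k,k+1\}\}.$$
Then $D^+_{j,I_j}\le D^*\le D^+_{j,[-2,2]}$. Since $\psi\le\delta$, we have $|M_j|\le T^2\delta^2D^*$.

Use this bound for one factor of $|M_j|^2$, and the triangle inequality for the other. The function $D^*$ is a sum of $T^{O(1)}$ products $f(X)f'(X')$ of 1-bounded functions, so Lemma 8 applies term by term. With Lemma 7(b),
$$\mathbb E|M_j|^2\le T^4\delta^2\bar\psi^2\,\mathbb E\big(D^*D^+_{j,I_j}\big)\ll\frac{L^3T^{1.001}\delta^2}{\varphi(j)^2}.$$
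By Lemma 7(b), $\mathbb E|M_j^\sharp|^2$ satisfies the same bound. Summing over $j>J_0$, we may take
$$V\ll L^3T^{1.001}\delta^2/J_0\ll T^{-0.005}$$
in Lemma 6.

All matrix entries are bounded by $T^{O(1)}$. Hence the claim and Lemma 6 show that (18) is
$$\ll L^4K^{-c}+T^{-0.002}\ll P_1^{-c}.$$

### Step 5. The smooth kernel

The contribution of $M^\sharp$ to (17) is
$$\ll L^3K\sup_\theta\ \mathbb E_N\Big|\sum_{j\le J}m_j\frac j{\varphi(j)}(G\overline{A_\theta})(N+hj)\Big|.\tag{19}$$
Expand $j/\varphi(j)=\sum_{d\mid j}\mu^2(d)/\varphi(d)$, and put $d_1=P_1^{1/2000}$. The terms $d>d_1$ contribute $O(1/d_1)$ to the inner sum.

For each $d\le d_1$, divide the range of $j$ into intervals of length $H=\lfloor T^{1/4}\rfloor$, and freeze $m_j$ on each interval. By (16) this costs $O(H/J)$. Now take absolute values and bound the frozen weights by $1/J$, which removes the dependence on the block.

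What remains are sums of $G\overline{A_\theta}$ over progressions of modulus $|h|d$ in intervals of length $|h|H$. By $(\ast)$, Lemma 5 applies to them. So the expectation in (19) is
$$\ll d_1^{-1}+d_1^3\big(P_1^{-1/500}+H/J\big)\ll P_1^{-1/2000}.$$
Since $K=P_1^{1/4000}$, this proves Proposition 9. ∎

## 6. Removing the amplifier: proof of Proposition 3

The amplifier fluctuates with $n$. We combine amplifiers at many scales to approximate the constant function $1$. Now take
$$\gamma=1,\qquad K=e^{\lambda^2},\qquad m=\lfloor\lambda^4\rfloor,\qquad T_i=\exp(L^{2/3})K^{4i}\quad(1\le i\le m).$$
Each $T_i$ is in the range allowed in §4.

By Lemma 4, the parts of $n$ and $n+h$ composed of primes in $(w,e^{2T_m}]$ are within negligible total variation of two independent squarefree integers. Each contains every such $p$ independently with probability $1/p$. All functions below are bounded by $(\log x)^{o(1)}$, so we may compute expectations in this model.

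**One scale.** For $T=T_i$, put $R_i=R_T$ and $R_i^\sharp=T(\log2)\Delta_K(n+h,n)$. The latter is real and $O(K)$. Lemma 7 with $j=1$ and $I=[\log J,\log2J]$ gives
$$\mathbb E|R_i-R_i^\sharp|\ll K^{-c},\qquad\mathbb E(R_i^\sharp)^2\ll\log K.$$
We have $\mathbb EA_0\gg1$ and $\mathbb E|A_\theta-A_0|\ll|\theta|T$. Therefore
$$\mathbb ER_i^\sharp=\frac{T\log2}{2\pi}\int\kappa(\theta T/K)|\mathbb EA_\theta|^2\,d\theta\gg1.$$

Define $R_i^\flat$ like $R_i^\sharp$, but omit the primes $p\le e^{T/K^3}$ from $A_\theta$. This changes $A_\theta$ by $O(|\theta|T/K^3)$ in mean, so $\mathbb E|R_i^\sharp-R_i^\flat|\ll1/K$. Since $R_i^\flat$ is also real and $O(K)$,
$$\mathbb E|R_i-R_i^\flat|\ll K^{-c},\qquad\mathbb ER_i^\flat\gg1,\qquad\mathbb E(R_i^\flat)^2\ll\lambda^2.$$
Put $\beta_i=\mathbb ER_i^\flat/\mathbb E(R_i^\flat)^2$. Then $0<\beta_i\ll1$, and
$$\mathbb E(1-\beta_iR_i^\flat)^2=1-\frac{(\mathbb ER_i^\flat)^2}{\mathbb E(R_i^\flat)^2}\le1-\frac c{\lambda^2}.\tag{20}$$

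**The partition of unity.** The $R_i^\flat$ depend on disjoint ranges of primes, so they are independent. Put
$$\Pi_i=\prod_{i<k\le m}(1-\beta_kR_k^\flat).$$
For $i\ge1$, $\Pi_i$ depends only on primes exceeding $e^{2T_i}$. It is therefore independent of $(R_i,R_i^\flat)$. Telescoping gives
$$1-\sum_{i=1}^m\beta_iR_i\Pi_i=\Pi_0+\sum_{i=1}^m\beta_i(R_i^\flat-R_i)\Pi_i.$$
By (20), $\mathbb E|\Pi_i|\le1$ and $\mathbb E|\Pi_0|\le(1-c/\lambda^2)^{m/2}$. Hence
$$\mathbb E_{n\sim x}\Big|1-\sum_{i=1}^m\beta_iR_i(n)\Pi_i(n)\Big|\ll e^{-c\lambda^2}.\tag{21}$$

**Conclusion.** Interchanging $g_1,g_2$ and replacing $h$ by $-h$ if necessary, assume $|1-\zeta|\ge\eta$. At a cost $O(1/w)$, we may also assume $g_1(p^\nu)=\xi^\nu$ and $g_2(p^\nu)=\zeta^\nu$ for $p>w$.

By $(\ast)$, applied to the shortened products, $\Pi_i(n)$ is an integral of products $v_1(n)v_2(n+h)$ against a measure of total variation at most $(O(K))^m=e^{O(\lambda^6)}$. Here $v_1,v_2$ are 1-bounded multiplicative functions that equal $1$ at powers of primes outside $(e^{2T_i},e^{2T_m}]$.

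Since $Q_1<w$ and $2T_m<(\log x)^{3/4}$, the functions $F=1_Sg_1v_1$ and $G=1_Sg_2v_2$ satisfy the hypotheses of Proposition 9 with $T=T_i$. With (21), we obtain
$$\mathbb E_{n\sim x}(1_Sg_1)(n)(1_Sg_2)(n+h)\ll e^{-c\lambda^2}+m\,e^{O(\lambda^6)}e^{-c\lambda^7}\ll e^{-c\lambda^2}.$$
This proves Proposition 3, and with it Theorems 1 and 2. ∎
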